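# Dynamic Range Emptiness in the Square Root of Predecessor Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study range emptiness and range reporting on a set of $n$ integers of $w$ bits that changes by insertions and deletions. Static sets admit constant query time. Every known dynamic solution, however, spends the time of a predecessor search on either updates or queries, which is $\Theta(\sqrt{\lg n/\lg\lg n})$ for the worst word size. We show that for every word size the true complexity is the square root of that of predecessor search, up to a factor $(\lg\lg n)^{O(1)}$. As a function of $n$ alone, we prove a cell-probe lower bound of $\Omega((\lg n/\lg\lg n)^{1/4})$, and we give a linear space word RAM data structure with expected time $O(\lg^{1/4}n\,\lg\lg n)$ per operation. The lower bound allows unlimited space and constant error probability, so it also covers approximate range emptiness.

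## 1 Introduction

In the range emptiness problem we store a set $S$ of $n$ keys from $[U]=\{0,\dots,U-1\}$, where $U=2^w$ and $w$ is the word size. A query asks whether an interval $[a;b]$ contains a key. In range reporting, it asks for a list of these keys.

The static problem is well understood. Miltersen et al. [12] obtained constant query time, and Alstrup, Brodal and Rauhe [1] did so in linear space. Goswami, Grønlund, Larsen and Pagh [9] considered the approximate version, with intervals of length up to $L$ and false positive rate $\varepsilon$. They showed that $\Theta(n\lg(L/\varepsilon))$ bits are necessary and sufficient, again with constant query time. Such *range filters* are used in databases, where supporting updates is a central concern [7].

The dynamic problem can be solved by predecessor search. Assume $w\le n\le U/2$ and put
$$\tau=\min\{\lg n/\lg w,\ \lg w\}.$$
The optimal time per operation for dynamic predecessor search is $O(\tau)$ and $\Omega(\tau/\lg\lg w)$ [14]. As a function of $n$ it is $\Theta(\sqrt{\lg n/\lg\lg n})$ [3, 5, 15]. Mortensen, Pagh and Pătraşcu [13] answered range queries in time $O(\lg\lg w)$, with update time $O(\lg w)$. At every point of their trade-off, an update still pays for a predecessor search. They conjectured that the two problems are equally hard when updates and queries are given the same time.

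> **Question.** What is the time per operation for dynamic range emptiness? Can updates and queries both be faster than predecessor search?

It may seem that an insertion has to locate its key among the others. But it can postpone this work and share it with later insertions, provided that queries can find the key in the meantime. We determine how much can be gained in this way.

**Our Results.** In Section 2 we prove that update time $t_u$ and query time $t_q$ satisfy
$$t_u\,t_q=\Omega\left(\min\left\{\frac{\lg n}{\lg w},\ \frac{\lg\lg L}{\lg\lg w}\right\}\right)$$
for intervals of length up to $L$. This holds with insertions only, unlimited space and two-sided error. For $L=U$ it gives $t_ut_q=\Omega(\tau/\lg\lg w)$. In particular, for large $n$ the update time of [13] is optimal for its query time, up to a factor $O((\lg\lg w)^2)$.

In Section 3 we give a Las Vegas data structure with linear space and time $O(\sqrt\tau\,(\lg\lg n)^2)$ for all operations, plus constant time per reported key. So for every word size the complexity is $\sqrt\tau$ up to a factor $(\lg\lg n)^{O(1)}$. For the worst word size it lies between
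$$\Omega\big((\lg n/\lg\lg n)^{1/4}\big)\quad\text{and}\quad O\big(\lg^{1/4}n\,\lg\lg n\big).$$
The best previous upper bound was $O(\sqrt{\lg n/\lg\lg n})$. Thus dynamic range reporting is polynomially easier than dynamic predecessor search.

The separation needs large words. For $w=\lg^{O(1)}n$ our upper bound gives no improvement, and the time per operation remains open between $\Omega(\sqrt{\lg w/\lg\lg w})$ and $O(\lg w)$. We therefore do not settle the conjecture of [13] when it is read as a statement about $w$ alone.

**Related Work on Integer Search.** As evidence for their conjecture, Mortensen et al. [13] proved bit-probe lower bounds for the greater-than function. These do not apply to range searching itself. Our lower bound uses round elimination [12, 15]. It also compares recently inserted keys with fresh ones after setting popular cells aside, an idea from lower bounds for buffered hashing [11, 16].

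Our data structure starts from Willard's binary search on prefix lengths [17]. Steps that reduce either the key length or the number of relevant keys are due to Beame and Fich [5]. Hu et al. [10] recently used a related grading of prefixes by popularity for deterministic dictionaries. We also use buffers [4], signatures [2], and marks at rounded prefix lengths as in [13]. The new ingredients are a table that advances many buffered searches at once, and a way for queries to find keys whose search is unfinished.

## 2 Lower Bounds

We work in the cell-probe model with $w$-bit cells and addresses. A range filter for intervals of length up to $L$ must in particular handle the universe $[L]$, so we state the result for that universe.

**Theorem 1.** *Let $L=2^\ell$ with $\ell\le w$, and let $t_u,t_q\ge1$. Consider a data structure maintaining a subset of $[L]$ under up to $n$ insertions. Suppose that for every $m\le n$, its first $m$ insertions make at most $mt_u$ writes in expectation. Suppose also that it answers each emptiness query with at most $t_q$ expected probes and error probability at most $1/3$. Then*
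$$t_ut_q=\Omega\big(\min\{\lg n/\lg w,\ \lg\ell/\lg\lg w\}\big).$$

Taking $\ell=w$ and $\lg w=\Theta(\sqrt{\lg n\lg\lg n})$ gives the bound in terms of $n$.

The proof associates $k\gg t_u$ nested query intervals with each key. An insertion cannot write a separate cell for each of them. Hence most of these queries share a rarely probed cell with a query for a shorter interval. We show that finding such a cell solves a predecessor problem.

By taking the majority of $O(1)$ copies and aborting long queries, we may assume that queries make $t=O(t_q)$ probes and err with probability at most $0.01$. This changes $t_u$ by a constant factor. All coins of the data structure are drawn in advance. Put $k=\lceil200t_u\rceil$ and suppose, for a sufficiently small constant $c>0$, that
$$kt\le c\min\{\lg n/\lg w,\ \lg\ell/\lg\lg w\}.\tag{1}$$
Then $w$ is large and $kt\le\lg w$. Below, $o(1)$ refers to growing $w$, and $\alpha=\lceil\lg^3w\rceil$. We write $x_{\le d}$ for the prefix of $x$ of length $d$, and we identify a prefix with the interval of keys that start with it.

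**A Communication Game.** Let $A\subseteq\{0,1\}^B$ be non-empty. An *exit* of $A$ is a string of length at most $B$ that is not a prefix of an element of $A$, although all its proper prefixes are. There are at most $B|A|$ exits, and each $y\in\{0,1\}^B\setminus A$ starts with exactly one. In the *exit game*, Alice has $y$, Bob has $A$, and Bob must output the exit of $y$.

**Lemma 1.** *There are $B=(\lg w)^{O(t)}$, $N=w^{O(t)}$ and a distribution $\mu$ on inputs $(A,y)$ with $|A|\le N$ for which the following holds. Every protocol with $2t$ alternating messages, starting with Alice, in which her messages have $\alpha$ bits and Bob's have $w+1$ bits, errs on $\mu$ with probability at least $1/4$.*

*Proof.* This is the predecessor lower bound of [12, 15], and we recall how the parameters arise. Let $\mathrm{PAR}_{B,N}$ be the game of computing the parity of $|\{z\in A:z\le y\}|$. The exit determines this parity, and Bob can send it as his last message. The conditions $y\notin A\neq\emptyset$ can be enforced with two more bits and one more element.

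In the $r$-fold version of a game $f$, one player has $r$ inputs to $f$. The other has one input, an index $i$, and the first player's inputs before the $i$'th. They must compute $f$ on the $i$'th input and the second player's input. The round elimination lemma [15] says the following. Suppose the $r$-fold game has a public coin protocol with error below $\delta$, in which the player with $r$ inputs starts by sending $l$ bits. Then $f$ has a protocol without this message, with the other message lengths unchanged, and with error below $\delta+\sqrt{l/r}$.

By [12], the $r$-fold version of $\mathrm{PAR}_{B,N}$ reduces to $\mathrm{PAR}_{rB,N}$ when Alice has the $r$ inputs: she concatenates them. It reduces to $\mathrm{PAR}_{B+1+\lceil\lg r\rceil,\,r(N+1)}$ when Bob has them: he pads each set to even size and prefixes its elements by its index.

Use $r=100t^2\alpha$ for Alice and $r=100t^2(w+1)$ for Bob. For suitable $B,N$ of the stated sizes, $2t$ eliminations turn a protocol with error below $1/4$ into one for $\mathrm{PAR}_{1,1}$ with no messages and error below $1/2$. This is impossible, and the minimax principle gives $\mu$. ∎

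**Hard Distribution.** For $1\le j\le k$, a *level-$j$ source* is a distribution on strings of length $\ell_j=\alpha B^{k-j}$. The level-$k$ source is the uniform distribution. For $j<k$, a random level-$j$ source is built as follows:

- Draw $A$ from its marginal under $\mu$.
- Give each non-empty prefix $u$ of an element of $A$ an independent uniform label $z_u\in\{0,1\}^{\ell_{j+1}}$.
- Give each exit $u$ an independent random level-$(j+1)$ source $\mathcal D_u$.

To sample from this source, draw $y$ from $\mu$ conditioned on $A$, and let $u$ be its exit. Output the labels of $y_{\le1},\dots,y_{\le|u|-1}$, then a sample from $\mathcal D_u$, and then $B-|u|$ uniform blocks of length $\ell_{j+1}$. By induction, a single sample from a random source is a uniform string.

We regard the choices made while sampling as part of the sample. A level-1 sample $x$ thus contains a level-$j$ sample for each $j$. Let $q_j(x)$ be the prefix of $x$ that ends where this level-$j$ sample ends.

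Put $F=(BN)^k$ and $n_0=F^2w^{400t}$. A level-1 source contains at most $F$ sources of each level. We have $n_0=w^{O(kt)}$ and $\ell_1=(\lg w)^{O(kt)}$. So (1) gives $2n_0\le n$, $\ell_1\le\ell$ and $\lg n_0=o(\alpha)$.

Our experiment draws a random level-1 source $\mathcal D$ and a uniform $\nu\in\{n_0+1,\dots,2n_0\}$. It inserts $\nu$ independent samples from $\mathcal D$, skipping repetitions. Let $M$ be the resulting memory.

A *fresh query* is $q_j(x)$ for a new sample $x$ and a uniform $j\in\{1,\dots,k\}$. It contains $\alpha$ new uniform bits, so its interval is non-empty with probability at most $2n_02^{-\alpha}=o(1)$.

**Recent Insertions.** Given $\mathcal D$, the coins and a memory, the *popularity* of a cell is the probability that a fresh query probes it. Popularities sum to at most $t$.

The bands $(1/(mw^2),\,w^2/m]$, for $m=F^2w^{4i}$ and $1\le i\le100t$, are disjoint. We may therefore fix one such $m\le n_0$ for which, over the whole experiment, a fresh query on $M$ probes a cell with popularity in the band with probability at most $0.01$.

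Let $\xi_1,\dots,\xi_m$ be the last $m$ samples, and let $P$ be the set of cells written while inserting them. Each of the $2n_0$ possible insertions is among the last $m$ with probability at most $m/n_0$. Hence $\mathbb E|P|\le2mt_u$.

Let $H$ be the set of cells with popularity above $w^2/m$ in $M$, so that $|H|\le tm/w^2$. Let $M'$ be the memory just before $\xi_1$, with the cells of $H$ overwritten by their contents in $M$. Then $M$ and $M'$ differ only on $P\setminus H$.

Call a cell *light* if its popularity in $M'$ is at most $1/(mw)$. Let $R_j(x)$ be the set of light cells that $q_j(x)$ probes on $M'$. Say that $(x,j)$ is *linked* if $R_j(x)$ meets $R_{j'}(x)$ for some $j'>j$.

**Lemma 2.** *For a fresh query, $(x,j)$ is linked with probability at least $0.96-o(1)$.*

*Proof.* Call a query *quiet* if, on $M'$, it answers *empty* and probes only light cells and cells of $H$.

With probability at least $0.98-o(1)$, a fresh query on $M$ answers *empty* and avoids the band. At most $|P|+tmw$ cells are in $P$ or are not light. Those among them that lie below the band have expected total popularity at most $(2mt_u+tmw)/(mw^2)=o(1)$ in $M$. If the query avoids these too, it runs identically on $M'$. So a fresh query is quiet with probability at least $0.98-o(1)$.

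Let $s$ be uniform in $\{1,\dots,m\}$. Call $(x,j)$ *isolated* if $R_j(x)$ is disjoint from all $R_{j'}(\xi_{s'})$ with $s'<s$. These sets contain at most $mkt$ light cells. So a fresh query is isolated with probability at least $1-kt/w$.

Next we replace $x$ by $\xi_s$. Let $Z$ consist of $\mathcal D$, the coins, $\nu$ and the samples before $\xi_1$. Let $\Gamma$ be the list of addresses and contents of $H$. It has entropy $O(tm/w)$, and $(Z,\Gamma)$ determines $M'$. By the chain rule,
$$\sum_{s=1}^m I(\xi_s;\Gamma\mid Z,\xi_{<s})=O(tm/w).$$
Given $(Z,\xi_{<s})$, the sample $\xi_s$ has law $\mathcal D$. Pinsker's inequality therefore shows that
$$(Z,\Gamma,s,\xi_{<s},\xi_s)\quad\text{and}\quad(Z,\Gamma,s,\xi_{<s},x)\tag{2}$$
have statistical distance $O(\sqrt{t/w})=o(1)$. Together with $j$, these tuples determine whether the query is quiet, isolated or linked.

So with probability at least $0.97-o(1)$, the query $q_j(\xi_s)$ is quiet and isolated, and it correctly answers *non-empty* on $M$. Its two runs then differ, so on $M'$ it probes a cell of $P\setminus H$. Since the query is quiet, this cell is light, and $R_j(\xi_s)$ meets $P$.

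The sets $R_j(\xi_s)$ of the pairs that are isolated and not linked are pairwise disjoint. At most $|P|$ of them meet $P$, which is an expected fraction of at most $2t_u/k\le0.01$ of all $mk$ pairs. Thus $(\xi_s,j)$ is linked with probability at least $0.96-o(1)$. Applying (2) again finishes the proof. ∎

**Protocol.** Fix a level $j$ at which $(x,j)$ is linked with probability at least $0.95$. Necessarily $j<k$. Given $(A,y)\sim\mu$, the players use public coins to draw:

- the coins of the data structure, and a random function hashing addresses to $\alpha$ bits;
- levels $1,\dots,j-1$ of $\mathcal D$ and the choices of $x$ on these levels, which select a position for a level-$j$ source and fix the prefix $p$ of $x$ before that position;
- the level-$j$ sources at all other positions;
- for every non-empty $u$ with $|u|\le B$, an independent random level-$(j+1)$ source $\mathcal D_u$ and one sample $z_u$ from it.

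They then proceed as follows.

1. Bob builds the missing source from $A$, using the labels $z_u$ for prefixes and the sources $\mathcal D_u$ for exits. He runs the experiment with new samples and computes $M'$.
2. For each exit $u$, the string $p\,z_{u_{\le1}}\cdots z_u$ is the query $q_{j+1}$ of a sample passing through $\mathcal D_u$. It determines $q_{j'}$ for all $j'>j$. Bob computes the union $\Lambda_u$ of the corresponding sets $R_{j'}$.
3. Alice simulates the query $q=p\,z_{y_{\le1}}\cdots z_{y_{\le B}}$, sending the hash of each address. Bob looks for this hash among the cells that were written in the experiment or belong to some $\Lambda_u$. He returns the contents of the matching cell in $M'$, or says that there is none. In the latter case Alice uses the initial contents of her cell.
4. Call an exit $u$ *likely* if a sample from $\mathcal D$ passes through $\mathcal D_u$ with probability at least $1/(100F)$. Bob outputs a likely exit $u$ for which $\Lambda_u$ contains a probed cell.

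**Analysis.** When $u$ is not an exit, $\mathcal D_u$ is used only to draw $z_u$, so $z_u$ is uniform. Hence $(\mathcal D,M',q)$ is distributed as $(\mathcal D,M',q_j(x))$ for a new sample $x$. A hash collision affects step 3 with probability at most $t(2n_0t_u+Fkt)2^{-\alpha}=o(1)$.

Let $u^*$ be the exit of $y$. It is likely with probability at least $0.99$, since there are at most $F$ sources on level $j+1$. If $(x,j)$ is linked, then $\Lambda_{u^*}$ contains a probed cell.

Now condition on $\mathcal D$, the coins, $M'$ and $x$, and consider a likely exit $u\neq u^*$. The string $z_u$ is still a new sample from $\mathcal D_u$. A cell lying in $\Lambda_u$ with probability $\pi$ therefore has popularity at least $\pi/(100Fk)$ in $M'$. Since $\Lambda_u$ contains only light cells, $\pi\le100Fk/(mw)$. Summing over $t$ probed cells and at most $F$ exits, a wrong exit qualifies in step 4 with probability at most $100F^2kt/(mw)=o(1)$.

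The protocol succeeds with probability at least $0.94-o(1)$. This contradicts Lemma 1 and proves Theorem 1.

## 3 Upper Bounds

Our data structure keeps a sparse random sample of $S$ in a trie. Every other key finds its place by a binary search for its longest prefix in the trie. The search pauses at a few *stations*, where the key waits for others. A batch of $g$ keys then advances together, using a table indexed by $g$-tuples of search states. Such a table is affordable only for a part of the trie with about $n^{1/g}$ keys. This leads to roughly $g$ stations and cost $g+\tau/g$ per key. Keys leave *hints* behind them, which queries can follow.

**Theorem 2.** *On a word RAM with multiplication, a set of $n\ge w$ integers of $w$ bits can be maintained in $O(n)$ expected words, with insertions and deletions in amortized expected time $O(t)$ and emptiness queries in expected time $O(t)$, where*
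$$t=\sqrt\tau\cdot\lg\left(2+\frac{\lg n}{\lg^2w}\right)\cdot\lg\lg w.$$
*Reporting takes an additional $O(1)$ expected time per key. Answers are always correct, and the expectations hold for every fixed sequence of operations.*

Clearly $t=O(\sqrt\tau(\lg\lg n)^2)$. Also $t=O(\lg^{1/4}n\lg\lg n)$. Indeed, if $\lg n\le\lg^2w$ then $\tau\le\sqrt{\lg n}$. Otherwise $\tau=\lg w$, and we use $\lg(2+z)=O(z^{1/4})$ for $z\ge1$.

We use hash tables with expected constant time operations. We also use dynamic fusion trees [14], which support updates and predecessor search on $m$ keys in time $O(1+\lg m/\lg w)$ and linear space. Their keys are kept in linked lists.

We may assume that $\lambda=\lg w$ is an integer. We rebuild with new coins whenever the number of updates reaches half the size of the set. From now on $n$ bounds the number of updates in one such phase, including the initial insertions, so $n=\Theta(|S|)$.

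Fix a small constant $\epsilon>0$ and then a large integer constant $C$. If $n\le w^C$, a fusion tree proves the theorem. If $w\le\lg^Cn$, the $O(\lambda)$ time structure of [17] with dynamic hashing does. So assume $n>w^C$ and $w>\lg^Cn$. Exponents in $w^{O(1)}$ will not depend on $C$.

### 3.1 Samples and Stations

Define integers $b_G<\dots<b_1<\lg n\le b_0$, and with them $G$, by
$$b_G=C\lambda,\qquad g_i=\left\lceil\sqrt{\min\{b_i/\lambda,\ \lambda\}}\right\rceil,\qquad b_{i-1}=b_i+\left\lfloor\frac{b_i}{20g_i}\right\rfloor.$$
Put $N_i=2^{b_i/(10g_i)}$. Then $N_i\ge w^2$ and $2^{b_{i-1}-b_i}\le\sqrt{N_i}$. Let $\beta=\lfloor\epsilon\lambda\rfloor$ if $\lg n\le\lambda^2$, and $\beta=\lceil\sqrt\lambda\rceil$ otherwise. In both cases $2^\beta\le w^\epsilon$.

While $b_i\le\lambda^2$, each step of the recurrence increases $\sqrt{b_i/\lambda}$ by $\Omega(1)$. Afterwards each step multiplies $b_i$ by $1+\Omega(1/\sqrt\lambda)$. Hence
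$$Q:=G+\lambda/\beta+2=O\big(\sqrt\tau\,\lg(2+\lg n/\lambda^2)\big).$$
Thus $Q\lg\lambda=O(t)$, and also $g_i\lg\lambda=O(t)$.

Each inserted key independently draws a random number, which puts it in nested sets $Y_1\subseteq\dots\subseteq Y_G$ with $\Pr[x\in Y_i]=2^{-b_i}$. Deleted keys leave these sets. The integers $0$ and $U-1$ belong to every $Y_i$ as sentinels. Their membership in $S$ is handled separately, so keys and query endpoints lie strictly between them.

The elements of $Y_G$ are *samples*, and the open intervals between consecutive samples are *gaps*. Let $T_i$ be the set of prefixes of elements of $Y_i$, and let $T=T_G$. The *class* of $v\in T$ is the least $i$ with $v\in T_i$. A key is *below* $v$ if it starts with $v$.

Each $Y_i$ is stored in a balanced search tree and a sorted list. A hash table stores, for every $v\in T$, its class and the smallest and largest samples below it. We say that $v$ *spans* $x$ if $x$ lies strictly between these two samples. If a non-sample $x$ is below $v$ but is not spanned by it, the table gives the gap of $x$ in constant time.

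We may assume that throughout the phase

- every gap contains at most $w2^{b_G}$ keys, and
- every prefix of class $i$ has at most $N_i$ elements of $Y_i$ below it.

Indeed, a given run of $w2^{b_G}$ keys avoids $Y_G$ with probability at most $e^{-w}$. The same bound holds for a run of more than $N_i$ elements of $Y_i$ avoiding $Y_{i-1}$. Finally $\mathbb E|Y_1|\le\sqrt{N_1}+2$, so $\Pr[|Y_1|>N_1]\le2^{-w}$ by a Chernoff bound. The total failure probability is $O(n^2G2^{-w})=2^{-\Omega(w)}$. If we encounter a failure, we finish the phase with a balanced search tree, at negligible expected cost.

Let $e(x)$ be the length of the longest prefix of a string $x$ that lies in $T$. A *state* is a pair $(j,v)$, where $0\le j\le\lambda$, $v\in T$, and $|v|<w$ is a multiple of $w/2^j$. Its *interval* is $[\,|v|,\,|v|+w/2^j)$, its *end* is $|v|+w/2^j$, and its class is that of $v$.

If $e(x)<w$, the *chain* of $x$ consists of the $\lambda+1$ states $(j,v)$ in which $v$ is a prefix of $x$ and the interval contains $e(x)$. These are the states of a binary search for $e(x)$. Classes are non-decreasing along a chain, and each state determines the states before it.

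A state $(j,v)$ is a *station* if $\beta$ divides $j$, or $j=\lambda$, or its class exceeds that of the preceding state. A chain has at most $Q$ stations.

**Lemma 3.** *Let $x\notin T$ be a $w$-bit string.*

*(a) We can test in time $O(1)$ whether a dyadic interval occurs in the chain of $x$.*

*(b) Given $0\le d<w$, we can find in time $O(\lg\lambda)$ the first state of this chain whose interval excludes $d$, or the last state if there is none.*

*(c) Given any state $\sigma$ and an earlier state of its chain, we can find in time $O(\lg\lambda)$ the next station after the earlier state, or report that there is none up to and including $\sigma$.*

*Proof.* For (a), $[d,d')$ occurs exactly when $x_{\le d}\in T$ and $x_{\le d'}\notin T$. For (b), binary search with (a) for the smallest dyadic interval around $d$ that occurs. The next interval of the chain is its half not containing $d$. For (c), binary search for the first increase in class, and compare with the next level that is $\lambda$ or a multiple of $\beta$. ∎

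### 3.2 Routing a Batch

We need two standard packing techniques in the style of [8].

First, $r$ fields stored at spacing $s$ can be moved to spacing $s'$ by one multiplication, a mask and a shift. This requires that the fields fit in the smaller spacing, that the larger spacing is at least $r+1$ times the smaller, and that $r\max\{s,s'\}=O(w)$. The multiplier has a 1-bit for each field, and the ratio ensures that no two shifted fields overlap.

Second, consider a constant-depth circuit of NOT gates and unbounded fan-in AND, OR and XOR gates, with $m\le w^{1/3}$ inputs and gates in total. It can be evaluated in constant time after $w^{O(1)}$ preprocessing. For each layer, spread the $m$ current values to spacing $m+1$ and make $m$ copies. Mask each copy to the inputs of one gate, and sum the bits within all copies by one multiplication. The low bits of the sums and a packed comparison give the gate values, which we compact again. This uses $O(m^3)$ bits.

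**Lemma 4.** *Let $(j,v)$ be a state of class $i$ with $j<\lambda$. From the elements of $Y_i$ below $v$, we can build in time $w^{O(1)}2^{b_i/2}$ a* router *with the following property. Given up to $g_i$ strings of $w$ bits whose chains contain $(j,v)$, it finds the next station of each, in total expected time $O(g_i\lg\lambda)$.*

*Proof.* Cut the $w/2^j$ bits following $v$ into $B\le2^\beta$ chunks of $\delta=\max\{1,w/2^{j+\beta}\}$ bits. For an input $x$, let $r(x)$ be the largest $r$ with $x_{\le|v|+r\delta}\in T_i$. Since $(j,v)$ is in the chain of $x$, we have $r(x)<B$. We first compute $r(x)$.

Let $\rho=\lceil2\lg N_i\rceil=O(\lg n)$. The *signature* of $x$ is obtained by hashing each chunk to $\rho$ bits with a random multiply-shift function, whose collision probability is at most $2^{1-\rho}$ [6]. As in [2], this takes constant time. If $\delta<(B+1)\rho$, first spread the chunks to spacing $(B+1)^2\rho$. Then hash the even and the odd chunks with one multiplication each, and compact the results. Barring collisions, $r(x)$ is the length of the longest common prefix, in $\rho$-bit characters, between this signature and the signatures of the at most $N_i$ elements of $Y_i$ below $v$.

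We find this length by a search with $O(g_i)$ steps, starting from a fixed record. A step computes a node name from the signature and the current record, and then reads the record of that node. There are two cases.

- If $b_i\le\lambda^2$, use a B-tree of degree $\Theta(w^\epsilon)$ on the stored signatures. Its height is $O(1+\lg N_i/\lambda)=O(g_i)$. A record holds the separators and the names of the children. The final record holds the two neighbours of the input signature, which give the answer in constant time.
- If $b_i>\lambda^2$, then $\beta=g_i$ and we binary search for $r(x)$. A record is a dyadic range of candidates. A node name consists of this range and a $\rho$-bit fingerprint of the signature's prefix whose length is the midpoint. Fingerprints are given by a random linear map over $\mathbb F_2$. The record of the node is the upper half of the range if a stored signature has this fingerprint at this length, and the lower half otherwise.

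In both cases node names have at most $4\lg N_i$ bits and records have $w^{O(\epsilon)}$ bits. The next name is computed by a constant-depth circuit of size $w^{O(\epsilon)}$. The answer is wrong with probability $O(BN_i2^{-\rho})=O(1/w)$.

For every $g_i$-tuple of names, tabulate the concatenation of their records in one word. The table has at most $N_i^{4g_i}\le2^{b_i/2}$ entries. For small $\epsilon$, the circuit consisting of $g_i$ parallel copies has size at most $w^{1/3}$. One evaluation and one table lookup therefore perform a step of all $g_i$ searches, and the whole batch takes time $O(g_i)$.

Verify each answer with two lookups in $T$. If it is wrong, find $r(x)$ by ordinary binary search in time $O(\lambda)$.

Now let $d=|v|+r(x)\delta$, and let $(j',v')$ be the state given by Lemma 3(b). Then $j'>j$. If $j'\ge\min\{j+\beta,\lambda\}$, there is a station on a level in $(j,j']$. Otherwise the interval of $(j',v')$ contains $e(x)\ge d$ and excludes $d$, so $|v'|>d$. Both numbers are multiples of $\delta$, hence $|v'|\ge d+\delta$ and $v'\notin T_i$. The class has increased, so again there is a station on a level in $(j,j']$. Lemma 3(c) finds the first one. ∎

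The output of a router does not depend on its hash functions. Its later inputs are therefore independent of them, and the expected time bound applies to every call.

### 3.3 Range Emptiness Data Structure

Each gap has a *bucket*. Each state with $j<\lambda$ has a router and a *buffer*, which holds fewer than $g_i$ keys if the class is $i$. Buckets and buffers are fusion trees on at most $w^{C+1}$ keys, so their operations take constant time. A hash table records where each key is stored.

A further dictionary maps strings to dyadic intervals. For a state $\sigma$ in the chain of $x$, the *hint of $x$ at $\sigma$* is the entry for the prefix of $x$ whose length is the end of $\sigma$. This prefix is not in $T$, so all keys below it have the same chain. The hint is *valid* if it names an interval of that chain.

To *post* a state of the chain at $\sigma$, we write its interval into this entry, unless the entry is already valid and at least as short. Thus a valid hint is only ever replaced by a later valid one.

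**Invariant.** Every non-sample key $x$ is of one of two kinds.

- It is *settled*. It lies in the bucket of its gap, and at every station of its chain its hint names the last state of the chain.
- It is *waiting* in the buffer of a station $(j,v)$ of its chain, and $v$ spans $x$. At every earlier station its hint is valid and names the next station or a later state.

Once the gap of $x$ is known, we can settle $x$ in time $O(Q\lg\lambda)$. We compute $e(x)$ from the two adjacent samples, list the stations by Lemma 3(c), post the last state at each of them, and add $x$ to the bucket.

**Updating a Non-Sample.** A new key arrives at the station with $j=0$. When $x$ arrives at $(j,v)$, we settle it if $v$ does not span it. This always happens for $j=\lambda$, because all samples below $v$ then lie on one side of $x$. Otherwise $x$ joins the buffer.

When a buffer of class $i$ reaches $g_i$ keys, we empty it and run the router. Each key posts its next station at the current one, and then arrives at that next station.

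To delete a non-sample, we remove it from its bucket or buffer and leave its hints in place.

**Updating a Sample.** Suppose a sample $y$ is inserted or deleted, and let $i$ be least with $y\in Y_i$. For $h\ge i$, let $I_h$ be the closed interval between the neighbours of $y$ in $Y_h$. Then $I_i\supseteq\dots\supseteq I_G$. We do the following.

1. For every sample in $I_i$ and each of its prefixes $v$, empty the buffers of all states $(j,v)$.
2. Update the sets $Y_h$ and the records of the prefixes of $y$. Rebuild the routers of those prefixes of $y$ that now have class at least $i$.
3. Discard the buckets inside $I_G$ and settle their keys anew. Also settle all keys removed in step 1, locating their gaps in the search tree for $Y_G$.
4. For each $i\le h<G$ and each non-sample $x\in I_h$, find the first state of class above $h$ in the chain of $x$, if there is one. Post the last state of the chain there.

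To check the invariant, note that the set of prefixes of $x$ in $T_h$ can change only if $h\ge i$ and $x\in I_h$. So keys outside $I_i$ keep their gaps, chains and stations.

If $x\in I_i$ is waiting at $(j,v)$, then $v$ spans $x$, and the samples adjacent to $x$ are below $v$. Hence step 1 removes $x$ and step 3 settles it. Step 3 also handles all other non-samples in $I_G$.

Finally, a settled key in $I_i\setminus I_G$ keeps its chain, so its old hints stay valid. Any new station of it is the first state of class above $h$, for some $h\ge i$ with $x\in I_h$. Step 4 covers these stations.

**Queries.** We first show how to search a known gap $(y,y')$. Let $z$ be the longest common prefix of $y$ and $y'$. Suppose a key $x$ of the gap waits at $(j,v)$. Since $v$ spans $x$, it is a prefix of $z$, and
$$|v|\le|z|\le e(x)<|v|+w/2^j.$$
So $(j,v)$ is a station in the chain of $z$. It therefore suffices to search the bucket and the buffers of these stations, which takes time $O(Q\lg\lambda)$.

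Now consider a query $[a;b]$. If $a=b$ we use the hash table of keys. Otherwise let $p$ be the longest common prefix of $a$ and $b$.

*Case 1: $p\in T$.* At least one of $p0$ and $p1$ is in $T$. The largest sample below $p0$, or the smallest below $p1$, gives consecutive samples
$$y\le p01\cdots1<p10\cdots0\le y'.$$
If $y\ge a$ or $y'\le b$, the answer is *non-empty*. Otherwise $[a;b]$ lies in the gap $(y,y')$, which we search.

*Case 2: $p\notin T$.* All keys in $[a;b]$ are non-samples with the same chain as $a$, and $e(a)<|p|$. Lemma 3(b) with $d=|p|$ gives the first state $\sigma$ of this chain whose end is at most $|p|$. List the stations up to $\sigma$. If $\sigma$ is not a station, run the router of the last listed station on $a$ alone, and append the result to the list.

From the last listed station onwards, all ends are at most $|p|$. So $a$ has the same hints there as every key in $[a;b]$. We now repeat the following step. Read the hint of $a$ at the last listed station. If it is valid, and Lemma 3(c) finds a further station at or before the state it names, append the next station. Otherwise stop.

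If the list reaches the last state, we know the gap of $a$. This gap contains $[a;b]$, and we search it. If we stop earlier, the invariant shows that no key of $[a;b]$ is settled or waiting at a later station. We then search the buffers of the listed stations.

In both cases a query handles $O(Q)$ stations and calls at most one router, so it takes expected time $O(t)$.

**Analysis.** A waiting key is settled as soon as its stations change, and it never waits again. It therefore takes part in at most $Q$ batches. By Lemma 4, the amortized expected cost of routing and settling it is $O(Q\lg\lambda)$.

Consider an update of a fixed key $y$. It lies in $Y_h$ with probability $2^{-b_h}$. Independently of this, $I_h$ contains $O(2^{b_h})$ keys and $O(2^{b_h-b_G})$ samples in expectation. The four steps thus have the following expected costs.

- Step 1, together with settling the keys it removes, costs $\sum_i2^{-b_i}2^{b_i-b_G}w^{O(1)}=O(1)$ for large $C$.
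- Step 2 costs $\sum_i2^{-b_i}w^{O(1)}2^{b_i/2}=O(1)$.
- The rest of step 3 costs $2^{-b_G}\cdot O(2^{b_G}Q\lg\lambda)=O(Q\lg\lambda)$.
- Step 4 scans the buckets in each $I_h$ and makes one binary search per key. It costs $\sum_h2^{-b_h}\cdot O(2^{b_h}\lg\lambda)=O(G\lg\lambda)$.

So the amortized expected update time is $O(t)$.

The trie and the routers are allocated in step 2, so they take $O(n)$ expected words over the phase. Buckets and buffers take $O(n)$ words.

The accounting above also shows that $O(nQ)$ hints are posted in expectation. We keep a log of all keys inserted in the phase, and represent the string of a hint by an index into this log and a length. A hash table entry, including its chaining pointer, then has $O(\lg n)$ bits, and we pack these entries into words. Since $Q\lg n=O(w)$, the hints take $O(n)$ expected words.

**Extension to Range Reporting.** The procedures above examine every bucket and buffer that can hold a key of the query interval, except when Case 1 finds a sample. Listing these keys takes constant time each. When Case 1 finds a sample, we walk along $Y_G$ in both directions and search every gap that meets $[a;b]$. If the interval contains $\mathit{occ}$ keys, the expected number of such gaps is at most $1+\mathit{occ}\cdot2^{-b_G}$. Each costs $O(t)$, and $t=O(2^{b_G})$, so the total expected time is $O(t+\mathit{occ})$. This completes the proof of Theorem 2.
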